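\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\ns}{\mathrm{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\prk}{prk}
\DeclareMathOperator{\ml}{ml}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[A polynomial Freiman--Ruzsa theorem for nilspaces]{A polynomial Freiman--Ruzsa theorem for $p$-homogeneous nilspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

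\begin{abstract}
We prove the higher-degree form of the polynomial Freiman--Ruzsa theorem in every characteristic. If the $(k+1)$-th derivative of a map $\F_p^n\to\F_p^N$ vanishes with probability $\delta$, then the map agrees with a polynomial of degree at most $k$ on a set of density $(\delta/2)^C$, where $C$ depends only on $p$ and $k$. No relation between $p$ and $k$ is assumed. The same bound holds for approximate morphisms from $\F_p^n$ to any $k$-step $p$-homogeneous nilspace. The main tool for low characteristic is an equivariant splitting theorem for ideals of multilinear forms. It implies that an approximately symmetric multilinear map is close in rank to a symmetric one, with only a linear loss.
\end{abstract}
\maketitle

\section{Introduction}

\noindent Higher-order Fourier analysis on vector spaces over $\F_p$ is built on results that recover a global polynomial from a small amount of polynomial behaviour on cubes. The best known is the inverse theorem for the Gowers norms, due to Bergelson, Tao and Ziegler \cite{BTZ,TZ1,TZ2}. Candela, Gonz\'alez-S\'anchez and Szegedy \cite{CGSS} gave another proof, and identified the \emph{$p$-homogeneous nilspaces} as the natural targets of polynomial maps in this setting. These arguments give no bounds, and in \cite{CGSS} it is asked whether an approach of such generality can be made effective.

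Since the work of Gowers \cite{Gow}, quantitative arguments have centred on approximate polynomials and their multilinear variants; see also \cite{Man,Pel}. An \emph{$n$-cube} in a vector space $V$ is a map $\omega\mapsto x+\omega_1h_1+\cdots+\omega_nh_n$ on $\{0,1\}^n$. A map $\varphi$ from a set $A\subset V$ to an abelian group \emph{respects} this cube if all its vertices lie in $A$ and $\partial_{h_1}\cdots\partial_{h_n}\varphi(x)=0$, where $\partial_h\varphi(x)=\varphi(x+h)-\varphi(x)$. The \emph{polynomials} of degree at most $k$ are the maps on $V$ respecting every $(k+1)$-cube.

\begin{question}\label{Q}
Must a map between vector spaces over $\F_p$ which respects a proportion $\delta$ of the $(k+1)$-cubes agree with a polynomial of degree at most $k$ on a set of density polynomial in $\delta$?
\end{question}

\noindent For $k=1$ this is Marton's conjecture, or the polynomial Freiman--Ruzsa conjecture, proved by Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}. For the multilinear variant, Gowers and Mili\'cevi\'c \cite{GM} obtained iterated exponential bounds, which Mili\'cevi\'c \cite{Mil3} recently made quasipolynomial. This gives quasipolynomial bounds in the inverse theorem in high characteristic. Peluse \cite{Pel} treated Question \ref{Q} directly for $k=2$ and $p\geq5$, with an exponential bound. Green and Peluse \cite{GP} then obtained polynomial bounds for the $U^4$ norm, which is the norm corresponding to $k=2$.

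When $p\leq k$ there is a further obstacle. To pass from a multilinear map to a polynomial one must make it symmetric, and averaging over $S_k$ is no longer possible. In fact Mili\'cevi\'c \cite{Mil1} found approximately symmetric forms that are far from every symmetric form. The quantitative results in low characteristic that we know of in the literature concern norms of small order \cite{GP,Mil2,Tid}.

Our main result answers Question \ref{Q} for all $p$ and $k$.

\begin{theorem}\label{thm:main}
For every prime $p$ and $k\geq0$ there is $C=C(p,k)$ with the following property. Let $V,H$ be finite-dimensional vector spaces over $\F_p$, let $A\subset V$, and suppose that $\varphi:A\to H$ respects a proportion at least $\delta$ of the $(k+1)$-cubes in $V$. Then there is a polynomial $P:V\to H$ of degree at most $k$ such that $\varphi(x)=P(x)$ for at least $(\delta/2)^C|V|$ points $x\in A$.
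\end{theorem}

\noindent In the language of property testing, the cube test for Reed--Muller codes with vector values has polynomial soundness throughout the high-error regime, including over $\F_2$.

The theorem extends to nilspace targets. We refer to \cite{Cand} for background, and write $\mc D_1(V)$ for an abelian group $V$ with its standard cubes. Following \cite{CGSS}, a nilspace $\ns$ is called $p$-homogeneous when each morphism $\mc D_1(\Z^n)\to\ns$, restricted to $[0,p-1]^n$, defines a morphism $\mc D_1(\F_p^n)\to\ns$. A map $A\to\ns$ respects a cube with vertices in $A$ if it sends it to a cube of $\ns$.

\begin{theorem}\label{thm:nil}
For every prime $p$ and $k\geq0$ there is $C=C(p,k)$ with the following property. Let $\ns$ be any $k$-step $p$-homogeneous nilspace, let $A\subset\F_p^n$, and suppose that $\varphi:A\to\ns$ respects a proportion at least $\delta$ of the $(k+1)$-cubes in $\F_p^n$. Then $\varphi$ agrees with a morphism $\mc D_1(\F_p^n)\to\ns$ on at least $(\delta/2)^Cp^n$ points.
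\end{theorem}

The proof has two main ingredients. Both are stated in terms of the rank $\rk\alpha$ of a multilinear map $\alpha:V_1\times\cdots\times V_m\to H$, meaning the partition rank of the associated form on $V_1\times\cdots\times V_m\times H^*$. The first ingredient extends \cite[Proposition 1.2]{GP} from matrices to all orders.

\begin{theorem}\label{thm:lin}
For every $p$ and $m\geq1$ there is $C$ with the following property. Let $W$ be the space of multilinear maps $V_1\times\cdots\times V_m\to H$, let $A$ be a subset of a vector space $G$, let $\varphi:A\to W$, and let $r\geq0$ be an integer. Suppose that
\[
\rk\big(\varphi(x_1)+\varphi(x_2)-\varphi(x_3)-\varphi(x_4)\big)\leq r
\]
for at least $\frac14p^{-r}|G|^3$ solutions of $x_1+x_2=x_3+x_4$ in $A$. Then there are a linear map $\Lambda:G\to W$ and $\tau\in W$ such that $\rk(\varphi(x)-\Lambda(x)-\tau)\leq C(r+1)$ for at least $p^{-C(r+1)}|G|$ points $x\in A$.
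\end{theorem}

The second ingredient is what removes the restriction on the characteristic.

\begin{theorem}\label{thm:sym}
For every $p$ and $k$ there is $C$ such that the following holds for every multilinear map $\alpha:V^k\to H$.
\begin{enumerate}
\item[(i)] If $\rk(\alpha-g\alpha)\leq r$ for all $g\in S_k$, then $\rk(\alpha-\sigma)\leq Cr$ for some symmetric multilinear map $\sigma$.
\item[(ii)] Let $k\geq p$. If $\alpha$ is symmetric and vanishes on a proportion at least $p^{-r}$ of the tuples with $v_1=\cdots=v_p$, then $\rk(\alpha-\sigma)\leq Cr$ for some symmetric multilinear map $\sigma$ vanishing on all such tuples.
\end{enumerate}
\end{theorem}

\noindent This is consistent with the example in \cite{Mil1}, since a map with values in $\F_p$ has rank at most $1$ in our sense. Similarly, Theorem \ref{thm:main} has content only when $H$ is large. We do not obtain polynomial bounds in the inverse theorem for complex-valued functions in low characteristic; see Remark \ref{rem:scalar}.

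Apart from classical facts and basic nilspace theory, we use two external results: the case $k=1$ of Theorem \ref{thm:main}, and the linear comparison of partition rank and analytic rank due to Chen and Ye \cite{CY}. Several ideas also come from earlier work. Cancelling some error terms by their rows and the others by their columns is taken from Green and Peluse \cite{GP}, and our version of it was also guided by Pirashvili's vanishing lemma \cite{Pir}. Passing first from a dense set to a subspace follows the plan of Mili\'cevi\'c \cite{Mil3}. Taylor expansion at a smooth point was used for partition rank by Cohen and Moshkovitz \cite{CM}. Obtaining a linear bound by repeatedly shrinking the error is the strategy of \cite{CY,MZ}. Theorem \ref{thm:sym} combines Tate's method of killing cycles \cite{Tate} with the Brauer quotient \cite{Broue}, and Lemma \ref{lem:ghost} is an approximate form of a splitting criterion of Bouc \cite{Bouc}.

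After the preliminaries in Section \ref{sec:prelim}, we deduce Theorems \ref{thm:main} and \ref{thm:nil} in Section \ref{sec:deduce}. Section \ref{sec:reg} develops a notion of regularity for families of forms, which is used to prove Theorem \ref{thm:lin} in Section \ref{sec:lin} and Theorem \ref{thm:sym} in Section \ref{sec:split}.

\section{Forms, rank and cubes}\label{sec:prelim}

\noindent We write $\F=\F_p$. Vector spaces are finite-dimensional over $\F$. Implied constants depend only on $p$ and on the degree or number of variables.

Let $I$ be a finite set of \emph{slots}, let $(V_i)_{i\in I}$ be vector spaces, and put $V_S=\prod_{i\in S}V_i$. For non-empty $S\subset I$, a \emph{form with support $S$} is a multilinear map $V_S\to\F$, and $T_S$ is the space of these forms. The support is \emph{proper} if $S\neq I$. We set $T_\emptyset=\F$ and $T=\bigoplus_{S\subset I}T_S$. This is an algebra, in which forms with disjoint supports are multiplied pointwise and forms with intersecting supports have product zero. It is the quotient of the polynomial ring $\F[V_I]$ by the monomials having degree at least $2$ in some slot.

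Families of forms are indexed, so repetitions are allowed. For a family $N$, we write $N_S$ for the subfamily with support $S$, $(N)$ for the ideal it generates in $T$, and $Z(N)\subset V_I$ for its zero set. The \emph{contractions} at $z\in V_I$ of a form $n\in T_S$ are the forms $n(v_{S'},z_{S\setminus S'})$ with $\emptyset\neq S'\subset S$; those with $S'\neq S$ are \emph{strict}. We denote by $N^z$ the family of all contractions of members of $N$. If $n(z)=0$, then $n(z+v)$ is the sum of the contractions of $n$.

For a multilinear map $\alpha:V_I\to H$, the rank $\rk\alpha$ is the least size of a family $N$ with $\alpha\in(N)\otimes H$. For $|I|\geq2$ and $\tau\in T_I$, the partition rank $\prk\tau$ is the least size of a family $N$ with proper supports such that $\tau\in(N)$.

\begin{theorem}[Chen and Ye {\cite[Theorem 1.1]{CY}}]\label{thm:CY}
If a multilinear map $\alpha:V_I\to H$ vanishes on a set of density $\beta$, then $\rk\alpha=O(\log(1/\beta))$.
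\end{theorem}

In the other direction we use Warning's theorem: if $s$ polynomials of degree at most $d$ have a common zero, then their zero set has density at least $p^{-ds}$. The next fact is essentially due to Lovett \cite{Lov}.

\begin{lemma}\label{lem:poscor}
The density of $Z(N\cup E)$ in $Z(N)$ is at least $p^{-|I||E|}$.
\end{lemma}

\begin{proof}
For $u\in V_I$ consider the number of $v\in Z(N)$ with $v+u\in Z(E)$. With the other coordinates fixed, the conditions on $v_i$ are affine, and setting $u_i=0$ makes them homogeneous. So the number is largest at $u=0$. Now average over $u$ and apply Warning's theorem to $E$.
\end{proof}

By H\"older's inequality, a set of density $\beta$ in $V_I$ contains a random grid $\prod_i\{v_i^1,\ldots,v_i^j\}$ with probability at least $\beta^{j^{|I|}}$. Grids with $j=2$ are called \emph{boxes}. A function on $V_I$ is \emph{degenerate} if it is a sum of functions each independent of some slot. Its alternating sum over any box is then zero.

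\begin{lemma}\label{lem:degen}
Let $\alpha:V_I\to H$ be multilinear and let $Y\subset V_I$ have density $\beta$.
\begin{enumerate}
\item[(i)] If $\alpha$ agrees on $Y$ with a degenerate function, then $\rk\alpha=O(\log(1/\beta))$.
\item[(ii)] The map $\alpha$ agrees with a degenerate function on a subset of $Y$ of density at least $\beta p^{-\rk\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each box in $Y$ gives a zero $v^1-v^2$ of $\alpha$, so (i) follows from Theorem \ref{thm:CY}. For (ii), write $\alpha=\sum_{n\in N}n\,t_n$ and fix the most popular values on $Y$ of the forms $n$.
\end{proof}

If $P$ is a polynomial of degree at most $k$ on $V$, we write $d^kP(u)=\partial_{u_1}\cdots\partial_{u_k}P$. This is symmetric and multi-additive, and $P(u_1+\cdots+u_k)-d^kP(u)$ is degenerate. Likewise, if $P$ has degree at most $|I|$ on $V_I$, then taking one derivative in each slot gives a multilinear map $\ml(P)$, and $P-\ml(P)$ is degenerate.

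Finally, we need the Gowers--Cauchy--Schwarz inequality for maps into nilspaces. This includes maps into an abelian group, equipped with the cubes of degree $n-1$.

\begin{lemma}\label{lem:GCS}
Let $\varphi$ be a map from $A\subset V$ to a nilspace $\ns$, and let $B\subset A$. If a proportion $\beta$ of the $n$-cubes in $V$ are respected and have base vertex in $B$, then $\varphi|_B$ respects a proportion at least $\beta^{2^n}$ of the $n$-cubes.
\end{lemma}

\begin{proof}
We are counting cubes of $\mc D_1(V)\times\ns$ with vertices in given subsets of the graph of $\varphi$. Being opposite faces of an $n$-cube is an equivalence relation on $(n-1)$-cubes, by concatenation \cite[Lemma 3.1.7]{Cand}. So the count is a sum, over the classes, of a product of two counts of faces. Apply the Cauchy--Schwarz inequality to this sum in each of the $n$ directions.
\end{proof}

\section{Approximate polynomials and approximate morphisms}\label{sec:deduce}

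\noindent In this section we deduce the main results from Theorems \ref{thm:lin} and \ref{thm:sym}. Theorems \ref{thm:main} and \ref{thm:lin} are proved by a joint induction. The first, in degree $k$, uses the second for $m<k$. The second, for a given $m$, uses the first in degrees at most $m$.

The case $k=0$ of Theorem \ref{thm:main} is trivial. The case $k=1$ is \cite{GGMT1,GGMT2}; it follows from the form stated in \cite[Proposition 1.4(1)]{GP} by fixing a base vertex. So let $k\geq2$ and assume the theorem in lower degrees. Put $r=\lceil\log_p(2/\delta)\rceil$, and call a set \emph{dense} if its density is $p^{-O(r)}$.

Say that $\varphi$ \emph{has symbol} $\alpha:V^k\to H$ if $\varphi(u_1+\cdots+u_k)-\alpha(u)$ agrees with a degenerate function on a dense set of tuples $u$ with sum in $A$. We use three observations.
\begin{enumerate}
\item[(a)] By Lemma \ref{lem:degen}(ii), a symbol may be changed by any map of rank $O(r)$.
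\item[(b)] If $\varphi$ has symbol $d^kP$, then $\varphi-P$ respects a dense set of $k$-cubes, as one sees by counting boxes.
\item[(c)] If $\alpha$ is symmetric and vanishes whenever $p$ arguments coincide, then $\alpha=d^kP$ for an $H$-valued polynomial $P$; see \cite{TZ2}. Indeed, take $P(x)=\sum_\mu\alpha(e^\mu)x^\mu/\mu!$, where $\mu$ runs over multi-indices of size $k$ with entries less than $p$, and $e^\mu$ lists each basis vector $e_i$ exactly $\mu_i$ times.
\end{enumerate}
The slight extra generality in the next lemma is needed only when $k=p$.

\begin{lemma}\label{lem:symbol}
Let $H$ be a subgroup of an abelian group $\tilde H$, and let $\varphi:A\to\tilde H$ agree modulo $H$ with a homomorphism $V\to\tilde H/H$. If $\varphi$ respects a dense set of $(k+1)$-cubes, then it has a symmetric symbol $\alpha:V^k\to H$. If $k>p$, we may also require $\alpha$ to vanish on a dense subset of the tuples with $v_1=\cdots=v_p$.
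\end{lemma}

\begin{proof}
Each $\partial_h\varphi$ is $H$-valued up to a constant. By induction, for a dense set of $h$ there is a polynomial $P_h$ of degree at most $k-1$, also $H$-valued up to a constant, such that
\begin{equation}\label{eq:Ph}
x,\,x+h\in A\quad\text{and}\quad\varphi(x+h)-\varphi(x)=P_h(x)
\end{equation}
for a dense set of $x$. Put $\sigma_h=d^{k-1}P_h$. Count $4$-cycles in the bipartite graph formed by these pairs $(x,x+h)$. For a dense set of quadruples $h_1+h_2=h_3+h_4$, the polynomial
\[
P_{h_1}(x)+P_{h_2}(x+h_1-h_4)-P_{h_3}(x)-P_{h_4}(x+h_1-h_4)
\]
has a dense zero set. Then $\sigma_{h_1}+\sigma_{h_2}-\sigma_{h_3}-\sigma_{h_4}$ has rank $O(r)$, by Lemma \ref{lem:degen}(i). Theorem \ref{thm:lin} gives multilinear maps $\alpha$ and $\tau$ such that, for a dense set of these $h$,
\begin{equation}\label{eq:sigmah}
\rk\big(\sigma_h-\alpha(h,\cdot)-\tau\big)=O(r).
\end{equation}
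Put $h=u_1$ and $x=u_2+\cdots+u_k$ in \eqref{eq:Ph}, and apply Lemma \ref{lem:degen}(ii) for each $h$. Since $\varphi(x)$ and $\tau$ do not depend on $u_1$, we find that $\varphi$ has symbol $\alpha$.

Let $\Omega\subset V^k$ be the dense set witnessing this, and let $g\in S_k$. Then $g\Omega$ witnesses the symbol $g\alpha$, and it has as many tuples with a given sum as $\Omega$ has. By the Cauchy--Schwarz inequality there is $t\in V^k$ with sum zero such that $\Omega\cap(g\Omega-t)$ is dense. On this set $\alpha(u)-(g\alpha)(u+t)$ agrees with a degenerate function, so $\rk(\alpha-g\alpha)=O(r)$. (This is a form of the symmetry argument of \cite{GT}.) By Theorem \ref{thm:sym}(i) we may take $\alpha$ to be symmetric, and \eqref{eq:sigmah} persists.

If $k>p$, then $\sigma_h$ vanishes when $p$ of its arguments coincide, because $\partial_v^p=0$ on $H$-valued functions. For a dense set of pairs $(h,h')$ the map $\alpha(h-h',\cdot)-\sigma_h+\sigma_{h'}$ has rank $O(r)$. The last claim now follows from Warning's theorem, applied on the space of tuples with $u_2=\cdots=u_{p+1}$.
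\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha$ be given by Lemma \ref{lem:symbol}. By (a), (b) and induction, it suffices to find an $H$-valued polynomial $P$ with $\rk(\alpha-d^kP)=O(r)$. For $k<p$ this is (c). For $k>p$ we first apply Theorem \ref{thm:sym}(ii).

Suppose that $k=p$. The map $\ell(v)=\alpha(v,\ldots,v)$ is linear, and to apply Theorem \ref{thm:sym}(ii) we must show that its kernel is dense. Write $H=p\tilde H$, where $\tilde H$ is a power of $\Z/p^2\Z$. Choose $w_i\in\tilde H$ with $pw_i=-\ell(e_i)$, and let $P_0(x)=\sum_i|x_i|w_i$, where $|x_i|\in[0,p-1]$ represents $x_i$. Since $\partial_1|x|=1-p\cdot1_{x=-1}$, the map $P_0$ has degree at most $p$, and
\[
d^pP_0(v_1,\ldots,v_p)=\sum_iv_{1,i}\cdots v_{p,i}\,\ell(e_i).
\]
By (c), we have $\alpha-d^pP_0=d^pP_1$ with $P_1$ being $H$-valued. So $\varphi-P_0-P_1$ respects a dense set of $p$-cubes. Apply Lemma \ref{lem:symbol}, (c) and (b) in degrees $p-1,\ldots,2$, subtracting an $H$-valued polynomial each time. We reach a map $\psi:A\to\tilde H$ that respects a dense set of $2$-cubes and satisfies $p\psi=\ell$.

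By the Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality \cite{TV}, there is a dense set $A'\subset A$ such that the $(p+1)$-fold sumset of the graph $\Gamma$ of $\psi|_{A'}$ has size at most $p^{O(r)}|\Gamma|$. This sumset contains $\Gamma+(\{0\}\times\ell(A'))$, which has size $|\Gamma||\ell(A')|$. Hence $\ell$ is constant on a dense set, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
We use induction on $k$, the case $k=0$ being trivial. Let $A'$ be the set of points at which a proportion at least $\delta/2$ of the cubes based there are respected. Then $A'$ is dense, and by Lemma \ref{lem:GCS} the restriction of $\varphi$ to any dense subset of $A'$ respects a dense set of $(k+1)$-cubes.

Let $\pi:\ns\to\ns_{k-1}$ be the canonical factor map. The nilspace $\ns_{k-1}$ is $p$-homogeneous \cite[Lemma 4.1]{CGSS}, and faces of respected cubes are respected. So $\pi\circ\varphi$ agrees with a morphism $g$ on a dense set $B\subset A'$. Viewed on $\Z^n$, the morphism $g$ lifts to $\ns$ by \cite[Corollary A.6]{CGSS}. Restricting the lift to $[0,p-1]^n$ gives a morphism $\tilde g:\mc D_1(\F_p^n)\to\ns$ with $\pi\circ\tilde g=g$.

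On $B$ we have $\varphi=\tilde g+\chi$, where $\chi$ takes values in the $k$-th structure group. This is an elementary abelian $p$-group \cite[Proposition 1.5]{CGSS}. Every $(k+1)$-cube respected by $\varphi|_B$ is respected by $\chi$ \cite[Theorem 3.2.19]{Cand}. Theorem \ref{thm:main} gives a polynomial $P$ of degree at most $k$ agreeing with $\chi$ on a dense set, and $\tilde g+P$ is the desired morphism.
\end{proof}

\section{Regular families of forms}\label{sec:reg}

\noindent The usual regularization of $r$ forms produces far more than $O(r)$ forms. Here we show that a linear number suffices if a defect of size $\eps r$ is tolerated.

In this section and in Subsection \ref{subsec:shrink} we work in an ultraproduct. The prime $p$ and the set $I$ are fixed, while spaces, families, sets, maps and an integer $r\geq1$ are internal. (The integer $r$ may be bounded.) A family is \emph{small} if its size is at most $Kr$ for some real $K$. The same word is used for dimensions and ranks, and for objects depending on parameters we require a single $K$. A set is \emph{dense} if its density is at least $p^{-Kr}$ for some real $K$, and \emph{sparse} otherwise.

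We also fix a real $\eps\in(0,1)$. The constants $K$ may depend on $\eps$, but the constants in $O(\cdot)$ never depend on $\eps$ or on any $K$. Probabilities refer to Loeb measure. By countable additivity, if a small object with some internal property exists with probability greater than $t$, then with probability greater than $t$ it can be chosen internally and with a single $K$. We use this without comment.

\begin{defn}\label{def:reg}
A small family $N$ is \emph{$\eps$-regular at $S$} if the following holds for each $s\in S$. For $t\in S\setminus\{s\}$ and $z\in V_{S\setminus\{s\}}$, let $U_t(z)$ be any small subspaces of $V_s^*$, with $U_t(z)$ independent of $z_t$. Then the space
\[
\mc K(z)=\Big\{\lambda\in\F^{N_S}:(\lambda\cdot N_S)(z,\cdot)\in\sum\nolimits_tU_t(z)\Big\}
\]
has dimension at most $\eps r$ for all $z$ outside a sparse set. The family is \emph{$\eps$-regular} if this holds at every $S$.
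\end{defn}

\noindent Regularity passes to subfamilies, and is a condition on each support separately. A subspace $W\leq\F^{N_S}$ is \emph{decomposable} if the forms $\lambda\cdot N_S$, $\lambda\in W$, lie in the ideal generated by a small family with supports strictly contained in $S$.

\subsection{Regularization}

\begin{lemma}\label{lem:decomp}
If $N$ is not $\eps$-regular at $S$, then $\F^{N_S}$ has a decomposable subspace of dimension at least $\eps r/2$.
\end{lemma}

\begin{proof}
Let $b=|S|$. If $b=1$ then $\mc K$ is a space of linear relations, so it is decomposable. Suppose that $b\geq2$ and that $\dim\mc K(z)>\eps r$ on a dense set $Y$. Let $R=\max(|N_S|,r)$ and let $M$ be a large standard integer.

If $y^0,\ldots,y^M$ are independent and uniform in $Y$, then by symmetry the expected dimension of $\mc K(y^0)$ modulo $\sum_{i\geq1}\mc K(y^i)$ is at most $R/M$. Write $y^i=z+u^i$ for $i\geq1$, with $z$ uniform. We can then fix $W=\mc K(y^0)$ and the $u^i$ so that $W$ has dimension at most $2R/M$ modulo $\sum_i\mc K(z+u^i)$, for all $z$ in a dense set $Y'$.

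For $\lambda\in\mc K(z+u^i)$, expand $(\lambda\cdot N_S)(z+u^i,\cdot)$ by multilinearity. Every term other than $(\lambda\cdot N_S)(z,\cdot)$ omits some $z_t$. Hence there are small subspaces $U'_t(z)$, independent of $z_t$, such that $(W\cdot N_S)(z,\cdot)$ has dimension at most $2R/M$ modulo $\sum_tU'_t(z)$, for all $z\in Y'$.

Let $\Theta$ be the multilinear map on $\prod_{i\in S}V_i^j$ that evaluates $W\cdot N_S$ at all $j^b$ points of a grid. Its components are indexed by $W^{[j]^S}$. For some $K$ independent of $j$, the grid in $V_{S\setminus\{s\}}$ lies in $Y'$ with probability at least $p^{-Krj^{b-1}}$. In that case the resulting functionals on $V_s$ span a space of dimension at most $Krj^{b-2}+2Rj^{b-1}/M$, and $\Theta$ vanishes if the $j$ vectors in $V_s$ annihilate them. So for a large standard $j$, the map $\Theta$ vanishes with probability at least $p^{-3Rj^b/M}$. By Theorem \ref{thm:CY}, its components lie in an ideal with $O(Rj^b/M)$ generators.

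Discard the generators with support $S$. The components lying in the ideal generated by the others form a subspace of codimension $O(Rj^b/M)$ in $W^{[j]^S}$. Its projection to one of the $j^b$ factors has codimension $O(R/M)$ in $W$. Setting to zero the vectors not used by that grid point shows that this projection is decomposable. For $M$ large its dimension is at least $\eps r/2$.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $N$ be $\eps$-regular.
\begin{enumerate}
\item[(i)] Outside a sparse subset of $V_I$, the Jacobian of $N$ has rank $|N|-O(\eps r)$.
\item[(ii)] Let $L=O(1)$ and let $Y\subset V_I$ be dense. There are $z^1,\ldots,z^L\in Y$ such that $N$, together with its strict contractions at these points, is $O(\eps)$-regular.
\end{enumerate}
\end{lemma}

\begin{proof}
When vectors are listed in blocks, the dimension of their space of relations is the sum of the dimensions of the relations in each block modulo the earlier blocks.

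(i) Order $I$ and attach each form to the last slot in its support. By block triangularity it suffices to bound the relations among the gradients $n(z,\cdot)\in V_s^*$ of the forms attached to $s$. List their supports by increasing size. The gradients in any block preceding $N_S$ are independent of some slot of $S\setminus\{s\}$. So Definition \ref{def:reg} applies after fixing the slots outside $S$, and Fubini's theorem gives the claim.

(ii) The forms with support $S'$ consist of $N_{S'}$ and of one block for each pair $(l,S)$ with $S\supsetneq S'$. List $N_{S'}$ first and the other blocks by increasing $|S|$. Regard the block $(l,S)$ as a function of $v_{S'}$ and $z^l_{S\setminus S'}$; as such it is $N_S$. Each earlier block is independent of some coordinate of $z^l_{S\setminus S'}$.

Fix $K$ and consider the tuples $(z^l)$ for which some block has more than $\eps r$ relations modulo the earlier ones and spaces $U_t$ of dimension at most $Kr$, on a set of density at least $p^{-Kr}$. These tuples form a sparse set, since otherwise Fubini's theorem would contradict the regularity of $N$. By countable saturation, some tuple in $Y^L$ avoids these sets for all $K$.
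\end{proof}

\begin{lemma}\label{lem:regularize}
Let $\xi_1,\ldots,\xi_q$ be independent uniform random variables, and let $\mc A$ be a down-closed collection of subsets of $[q]$. For $A\in\mc A$, let $N_A$ be a small family depending on $(\xi_i)_{i\in A}$. For every $L$ there are small families $N'_A$, depending on the same variables, with the following properties.
\begin{enumerate}
\item[(i)] Each $N_A$ lies in the ideal generated by the $N'_B$, $B\subset A$. Each new support is contained in an original one.
\item[(ii)] Take $L$ independent copies $\xi_i^l$ of each variable. The union of the families $N'_A\big((\xi_i^{l_i})_{i\in A}\big)$, over $A\in\mc A$ and $l\in[L]^A$, is $\eps$-regular with probability $1-O(\eps)$, and surely if $q=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the supports $S$ by decreasing size. List the $M$ blocks $(A,l)$ by increasing $|A|$. Suppose that regularity at $S$ fails with probability greater than $\eps$. By Lemma \ref{lem:decomp} there is a block $(A,l)$ for which the following event has probability greater than $\eps/M$: a space $W$ of combinations of its forms with support $S$, with $\dim W\geq\eps r/2M$, lies in the ideal generated by the earlier blocks of support $S$ and a small family $D$ with smaller supports.

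Fix the variables not occurring in this block so that the probability remains greater than $\eps/M$. Each earlier block now depends only on the variables indexed by some $B\subsetneq A$, and we add it to $N_B$. On the event above, add $D$ to $N_A$ and replace its forms with support $S$ by the combinations given by a basis of a complement of $W$. This preserves (i).

The expected number of forms with support $S$ in $N_A$ drops by at least $\eps^2r/2M^2$, and it increases only in families $N_B$ with $B\subsetneq A$. By downward induction on $|A|$, each $A$ is used only finitely often. So the process ends, and we move to the next support.
\end{proof}

Lemmas \ref{lem:regularize} and \ref{lem:smooth}(i), applied to an ultraproduct of supposed counterexamples, give the following finitary statement.

\begin{corollary}\label{cor:smooth}
For every $\eps>0$ there is $K$ such that any $r$ forms lie in an ideal $(N)$ with $|N|\leq Kr$, where the Jacobian of $N$ has rank at least $|N|-\eps r$ at some point of $Z(N)$.
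\end{corollary}

\subsection{Intersections and gluing}

Let $|I|\geq2$. For $\tau,\tau'\in T_I$ we write $\tau\equiv\tau'\bmod N$ if $\tau-\tau'\in(N\cup E)$ for some family $E$ of $O(\eps r)$ forms with proper supports. We omit $N$ if it is empty.

Given a sum $\sum_{n\in N}n\,t_n\in T_I$ and a proper support $S$, we regard the coefficients $t^S=(t_n)_{n\in N_S}$ as one form on the slots $(I\setminus S)\cup\{*\}$, with $V_*=\F^{N_S}$. Congruences for $t^S$ refer to this set of slots, and use only the members of a family that are supported in $I\setminus S$. Substituting the forms $n$ for the coordinates of $V_*$ shows that
\begin{equation}\label{eq:subst}
t^S\equiv0\bmod N'\quad\Longrightarrow\quad\sum\nolimits_{n\in N_S}n\,t_n\equiv0\bmod\{n'\in N':\supp n'\subset I\setminus S\}.
\end{equation}

\begin{proposition}\label{prop:glue}
Let $N=N_0\sqcup N_1\sqcup\cdots\sqcup N_L$ be an $O(\eps)$-regular family with proper supports, all contained in $I_0\subset I$, where $1\leq L=O(1)$.
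\begin{enumerate}
\item[(i)] If $\sum_{n\in N}n\,t_n\equiv0$, then $t^S\equiv0\bmod N$ for every support $S$.
\item[(ii)] If $L>|I_0|$ and $\tau\equiv0\bmod N_0\cup N_i$ for all $i\in[L]$, then $\tau\equiv0\bmod N_0$.
\item[(iii)] If $\tau_i\equiv\tau_j\bmod N_0\cup N_i\cup N_j$ for all $i,j\in[L]$, then there is $\tau$ with $\tau\equiv\tau_i\bmod N_0\cup N_i$ for all $i\in[L]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $|I_0|$. If $I_0=\emptyset$ then $N$ is empty and there is nothing to prove.

(i) Write the hypothesis as $\sum_{n\in N\cup E}n\,t_n=0$. Let $Y$ be the set of common zeros of all these $n$ and $t_n$ at which Lemma \ref{lem:smooth}(i) holds. It is dense, by Warning's theorem. Given $z\in Y$, choose $N'\subset N$ with independent differentials at $z$ and $|N\setminus N'|=O(\eps r)$. Let $E'$ consist of the forms $n$ and $t_n$ with $n\in(N\cup E)\setminus N'$.

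The local ring of $\F[V_I]$ at $z$ has derivations $D_n$, $n\in N'$, with $D_nn'=1_{n=n'}$ for $n'\in N'$. Applying them to the relation shows that every $t_n$ lies in the ideal of this ring generated by $N'\cup E'$. Map the local ring to $T$ by Taylor expansion, $f\mapsto f(z+v)$. The top component of $t_n(z+v)$ is $t_n$. Hence all the $t_n$ lie in $(N^z\cup(E')^z)$, and so $t^S\equiv0\bmod N^z$.

Choose $|I_0|$ points of $Y$ as in Lemma \ref{lem:smooth}(ii). Now apply (ii) for $I_0\setminus S$, with $N$ as the base family and the strict contractions at these points as the other families.

(ii) Write $\tau\equiv\sum_{n\in N_0\cup N_1}n\,t_n$. Let $S$ be a support occurring in $N_1$, and let $t$ be the coefficients of $(N_1)_S$. For $i\geq2$, subtract a representation of $\tau$ using $N_0\cup N_i$. By (i) we get $t\equiv0\bmod N_0\cup N_1\cup N_i$. By (ii) for $I_0\setminus S$, it follows that $t\equiv0\bmod N_0\cup N_1$. So \eqref{eq:subst} lets us delete $(N_1)_S$ from $N_1$ while keeping the hypothesis. Repeat until $N_1$ is empty.

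(iii) Assume $L\geq2$ and fix a support $S$. Choose representations of the differences $\tau_i-\tau_j$, antisymmetric in $i,j$, and let $t_{ij}$ be the coefficients of $(N_i)_S$. Adding the representations around a triangle $i,j,l$ and using (i) gives
\[
t_{ij}\equiv t_{il}\bmod N_0\cup N_i\cup N_j\cup N_l.
\]
By (iii) for $I_0\setminus S$, there is $t_i$ with $t_i\equiv t_{ij}\bmod N_0\cup N_i\cup N_j$ for all $j\neq i$. Subtract $\sum_{n\in(N_i)_S}n\,t_{i,n}$ from $\tau_i$. By \eqref{eq:subst}, the hypothesis now holds with $(N_i)_S$ deleted for all $i\geq1$. After treating every support, all the $\tau_i$ are congruent modulo $N_0$, and we take $\tau=\tau_1$.
\end{proof}

\section{Approximate homomorphisms into spaces of multilinear maps}\label{sec:lin}

\noindent In this section we prove Theorem \ref{thm:lin}. Write $c_\varphi(x,y)=\varphi(x+y)-\varphi(x)-\varphi(y)$. The main step reduces the rank of $c_\varphi$ by a large factor, assuming that this rank is bounded for most pairs.

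\begin{proposition}\label{prop:shrink}
Let $|I|\geq2$. There is $\eta>0$ such that for every $\theta>0$ there is $K$ with the following property. Let $A\subset G$, $\varphi:A\to T_I$ and $r\geq1$. Suppose that a proportion at least $1-\eta$ of the pairs $(x,y)\in G^2$ satisfy $x,y,x+y\in A$ and $\prk c_\varphi(x,y)\leq r$. Then there are $\psi:A\to T_I$, $\tau\in T_I$ and an integer $0\leq s\leq\theta r$ such that $\prk(\varphi(x)-\psi(x))\leq Kr$ on $A$, and a proportion at least $\frac12p^{-s}$ of the pairs satisfy $x,y,x+y\in A$ and $\prk(c_\psi(x,y)-\tau)\leq s$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
We prove by induction on $r$ that the conclusion holds with $C_0+C_*r$ in place of $C(r+1)$. The case $r=0$ is Theorem \ref{thm:main} in degree $1$, and it fixes $C_0$. Let $r\geq1$ and $Y=V_1\times\cdots\times V_m$.

\smallskip\noindent\textbf{Step 1: passing to a subspace.} Here dense means of density $p^{-O(r)}$. For $z$ in a dense set $Y'\subset Y$, the map $x\mapsto\varphi(x)(z)$ respects a dense set of $2$-cubes. So there are a linear map $\Lambda_z:G\to H$ and a dense set $A_z\subset A$ on which $\varphi(x)(z)-\Lambda_zx$ is constant.

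For an $(m+1)$-cube $\mathrm q$ with vertices in $Y'$, let $D_{\mathrm q}$ be the alternating sum of the $\Lambda_z$ over its vertices. For a dense set of pairs $(x,x')$, the set of $z$ with $x,x'\in A_z$ is dense, so it contains a dense set of cubes. These cubes satisfy $D_{\mathrm q}(x-x')=0$, as $\varphi(x)-\varphi(x')$ has degree at most $m$. Hence, for some $\gamma=p^{-O(r)}$, there is a set $\mc C$ of cubes of density at least $\gamma$ such that $\ker D_{\mathrm q}$ has density at least $\gamma$ for all $\mathrm q\in\mc C$.

Let $\kappa=\eta\gamma^3/4$. For each $x\in G$, apply Theorem \ref{thm:main} in degree $m$ to $z\mapsto\Lambda_zx$, and remove the agreement set. Repeat as long as a proportion $\kappa^{2^{m+1}}$ of the cubes is still respected. We get a list $\mc L_x$ of at most $M=p^{O(r)}$ polynomials, each agreeing with this map on a dense set. Let $B_x\subset Y'$ be what remains. By Lemma \ref{lem:GCS}, the cubes with $D_{\mathrm q}x=0$ and base vertex in $B_x$ have density at most $\kappa$.

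Call $z$ \emph{bad} for $(x,y)$ if it is a zero of a polynomial in $\mc L_{x+y}-\mc L_x-\mc L_y$ whose zero set has density less than $\kappa/M^3$. The bad points have density at most $\kappa$. By averaging we find $\mathrm q\in\mc C$, with base vertex $z_0$ and $G_0=\ker D_{\mathrm q}$, such that for a proportion at least $1-\eta$ of the pairs in $G_0^2$ the point $z_0$ is not bad and is outside $B_x\cup B_y\cup B_{x+y}$.

Let $A'=\{x\in G_0:z_0\notin B_x\}$. For $x\in A'$ choose $P_x\in\mc L_x$ with $P_x(z_0)=\Lambda_{z_0}x$, and put $\varphi'(x)=\ml(P_x)$. For the pairs just described, $P_{x+y}-P_x-P_y$ vanishes at $z_0$, and therefore on a dense set. By Lemma \ref{lem:degen}(i), we have $\rk c_{\varphi'}(x,y)\leq C_1r$ with $C_1=O(1)$.

\smallskip\noindent\textbf{Step 2: induction.} Apply Proposition \ref{prop:shrink} to $\varphi'$, regarding $H^*$ as an additional slot. By the Cauchy--Schwarz inequality, the resulting map $\psi$ satisfies the hypothesis of the theorem with parameter $2s\leq2\theta C_1r$. This is less than $r$ if $\theta$ is small. Put $R=C_0+2sC_*+KC_1r+r$. From now on dense means of density $p^{-O(R)}$. We obtain $\tau$ and a linear map $\Lambda$, which we extend to $G$, such that $\rk(\varphi'(x)-\Lambda(x)-\tau)\leq R$ for a dense set of $x$. Subtracting $\Lambda(x)(z)$ from $\varphi(x)(z)$, $\Lambda_zx$ and $P_x(z)$, we may assume that $\Lambda=0$.

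\smallskip\noindent\textbf{Step 3: returning to $\varphi$.} By Lemma \ref{lem:degen}(ii), for a dense set of $x$ the function $z\mapsto\Lambda_zx-\tau(z)$ agrees with a degenerate function on a dense subset of $Y'$. So for a dense set of boxes in $Y'$, the alternating sum of the $\Lambda_z$ is constant on a dense set of $x$, and hence has rank $O(R)$. Fix one corner of the box. We get a degenerate function $z\mapsto\Lambda'_z$ with values in $\mathrm{Hom}(G,H)$, such that $\Lambda_z-\Lambda'_z$ has rank $O(R)$ for a dense set of $z\in Y'$.

For such $z$, a dense set of pairs $x,x'\in A_z$ have $x-x'\in\ker(\Lambda_z-\Lambda_z')$, and then
\[
(\varphi(x)-\varphi(x'))(z)=\Lambda'_z(x-x').
\]
Thus, for a dense set of pairs in $A^2$, the map $\varphi(x)-\varphi(x')$ agrees with a degenerate function on a dense set, and so has rank $O(R)$. Fixing $x'$ gives the conclusion with bound $C_2R$, where $C_2=O(1)$ does not depend on $\theta$. Finally take $\theta=1/(4C_1C_2)$ and $C_*=2C_2(C_0+KC_1+1)$.
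\end{proof}

\subsection{Proof of Proposition \ref{prop:shrink}}\label{subsec:shrink}

Take an ultraproduct of counterexamples with $K\to\infty$, and use the conventions of Section \ref{sec:reg}. It suffices to find $\psi$ as in the statement with $\varphi-\psi$ of small rank. Let $\eps\leq\eta$ be small in terms of $\theta$, and extend $\varphi$ by zero to $G$. We say that an event \emph{usually} holds if it has probability $1-O(\eta)$.

Let $\mc S$ be a down-closed collection of proper supports. Given a fixed small family $J$ with proper supports, write $\tau\in\langle N\rangle$ if $\tau\equiv0\bmod J\cup N\cup D$ for some small family $D$ with supports in $\mc S$. Here $D$ may depend on all parameters, whereas $J$ depends on none. Call $\varphi$ \emph{$\mc S$-additive} if for some $J$ we usually have $c_\varphi(x,y)\in\langle\emptyset\rangle$. By assumption this holds when $\mc S$ contains all proper supports.

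\begin{lemma}\label{lem:onesupport}
Let $\mc S$ and $\mc S\cup\{S\}$ be down-closed. If $\varphi$ is $(\mc S\cup\{S\})$-additive, then there is an $\mc S$-additive map $\psi$ such that $\varphi-\psi$ has small rank everywhere.
\end{lemma}

\begin{proof}
The notation $\langle\cdot\rangle$ refers to $\mc S$. Call a family \emph{left} if its supports lie in $S$, and \emph{right} if they lie in $I\setminus S$. We denote left families by $C$ and right families by $R$, and display the variables on which they depend. Usually $c_\varphi(x,y)$ differs from an element of $\langle\emptyset\rangle$ by a small sum of products $nn'$ with $n\in T_S$ and $n'\in T_{I\setminus S}$. So it lies both in $\langle C(x,y)\rangle$ and in $\langle R(x,y)\rangle$, for suitable small families, and we may use whichever we like.

We need two remarks. First, no support is both left and right. So we can regularize $J$, then apply Lemma \ref{lem:regularize} to the left families together with the left part of $J$, and then do the same on the right. The union of all the families is then usually regular, however the variables on the left are related to those on the right. This only enlarges the ideal $(J)$. Secondly, parts (ii) and (iii) of Proposition \ref{prop:glue} remain valid for $\langle\cdot\rangle$. Indeed, by Lemma \ref{lem:regularize} with $q=0$, all the forms involved whose supports are in $\mc S$ can be replaced by one regular family with supports in $\mc S$, which we put in $N_0$. Let $L=|I|+1$.

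\smallskip\noindent\textbf{Step 1.} Let $\mathbf q=(a,a',b,b')$ be uniform in the group of quadruples with $b-a=b'-a'$, and put $\Delta(\mathbf q)=\varphi(b)-\varphi(a)-\varphi(b')+\varphi(a')$. We claim that usually
\begin{equation}\label{eq:mixed}
\Delta(\mathbf q)\in\langle C(a),C(a'),R(b),R(b')\rangle
\end{equation}
for suitable small families. Write $\mathbf q=u+w$, with $u$ uniform in the same group and independent of $\mathbf q$. Then
\[
\Delta(\mathbf q)=\Delta(u)+\Delta(w)+\sum\nolimits_{i=1}^4\pm\,c_\varphi(u_i,w_i),
\]
and each of $\Delta(u)$ and $\Delta(w)$ is a difference of two values of $c_\varphi$. Use left families for $\Delta(u)$ and the terms $i=1,2$, and right families for the rest. We get that usually
\[
\Delta(\mathbf q)\in\langle C_0(u),C_1(a,u),C_2(a',u),R_0(w),R_1(b,w),R_2(b',w)\rangle.
\]
Take $L$ independent choices $u^l$, and let $w^l=\mathbf q-u^l$. The variables $a,a',u^1,\ldots,u^L$ are independent, and so are $b,b',w^1,\ldots,w^L$. Regularize on each side, allowing no family to depend on both $a$ and $a'$, or on both $b$ and $b'$. Let $N_l$ consist of the families involving $u^l$ or $w^l$. Proposition \ref{prop:glue}(ii) removes them. Each remaining family depends on at most one of $a,a',b,b'$, and taking unions gives \eqref{eq:mixed}.

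\smallskip\noindent\textbf{Step 2.} Regularize $C$ and $R$ for $L+1$ copies. Let $x,a,a_1,\ldots,a_L$ be independent and uniform. By \eqref{eq:mixed}, the forms $\tau_i=\varphi(a_i+x)-\varphi(a_i)$ usually satisfy the hypothesis of Proposition \ref{prop:glue}(iii), with $N_i=C(a_i)\cup R(a_i+x)$. Let $\psi(x)$ be the resulting form, chosen without reference to $a$. By \eqref{eq:mixed} again, $\psi(x)-\varphi(a+x)+\varphi(a)$ usually lies in $\langle C(a),R(a+x),N_i\rangle$ for every $i$. Proposition \ref{prop:glue}(ii) then gives
\begin{equation}\label{eq:psi}
\psi(x)-\varphi(a+x)+\varphi(a)\in\langle C(a),R(a+x)\rangle.
\end{equation}
Also $\psi(x)-\varphi(x)=\psi(x)-\tau_1+c_\varphi(x,a_1)$ usually has small rank. Fix $a_1,\ldots,a_L$ so that both statements usually hold, and set $\psi(x)=\varphi(x)$ where the second one fails.

\smallskip\noindent\textbf{Step 3.} Let $x,y,a,a'$ be independent and uniform, and put $b=a+x$ and $b'=a'+y$. Apply \eqref{eq:psi} to $(x,a)$, $(y,a')$ and $(x+y,a+a')$. Up to the errors in \eqref{eq:psi}, the form $c_\psi(x,y)$ equals $c_\varphi(b,b')-c_\varphi(a,a')$. Hence usually
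\[
c_\psi(x,y)\in\langle C'(a,a'),R'(b,b')\rangle.
\]
Take $L$ independent choices of $(a,a')$. The corresponding pairs $(b,b')$ are also independent. After regularizing, Proposition \ref{prop:glue}(ii) shows that usually $c_\psi(x,y)\in\langle\emptyset\rangle$.
\end{proof}

Applying the lemma once for each proper support, we may assume that $\varphi$ is $\emptyset$-additive, with $J$ being $\eps$-regular. If $\eta$ is small enough, then with probability at least $3/4$ we have $x,y,x+y\in A$ and
\[
c_\varphi(x,y)=\sum\nolimits_{n\in J\cup E}n\,t_n,\qquad|E|=O(\eps r),
\]
where $E$ and the $t_n$ depend on $(x,y)$. By Lemmas \ref{lem:poscor} and \ref{lem:smooth}(i), we can choose $z\in Z(J)$ with two properties. The first is that, for a proportion at least $\frac12p^{-s_0}$ of all pairs, the above holds and $n(z)=t_n(z)=0$ for all $n\in E$; here $s_0=O(\eps r)$ is an integer. The second is that a subfamily $J'$ with $|J\setminus J'|=O(\eps r)$ has independent differentials at $z$.

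Extend $J'$ to a system of formal coordinates at $z$. Let $\rho$ be the endomorphism of the completed local ring that sets the coordinates in $J'$ to zero and fixes the others. For $\tau\in T_I$, let $\Pi\tau$ be the component with support $I$ of the Taylor expansion of $\rho(\tau)$ at $z$. Then $\Pi$ is linear and $\tau-\Pi\tau\in(J^z)$. Hence $\psi=\Pi\circ\varphi$ differs from $\varphi$ by small rank.

For the pairs selected above, $\rho(c_\varphi(x,y))=\sum_{n\notin J'}\rho(n)\rho(t_n)$ has $O(\eps r)$ terms. The constant term of $\rho(n)$ is zero and that of $\rho(t_n)$ is $t_n(z)$. Therefore
\[
\prk\Big(c_\psi(x,y)-\sum\nolimits_{n\in J\setminus J'}t_n(z)\,\rho(n)_I\Big)=O(\eps r).
\]
The subtracted form takes at most $p^{|J\setminus J'|}$ values, and we let $\tau$ be the most popular one. This proves the proposition with an integer $s=O(\eps r)\leq\theta r$.\qed

\section{An equivariant splitting theorem for ideals of forms}\label{sec:split}

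\noindent We return to the finitary setting. Let $I=[k]$ and $V_i=V$, so that $S_k$ acts on $T$. We shall deduce Theorem \ref{thm:sym} from the following result.

\begin{theorem}\label{thm:split}
Let $J$ be an ideal of $T$ generated by $r$ forms. There are an ideal $J'$ generated by $O(r)$ forms and an $S_k$-equivariant linear map $\Pi:T_I\to J'\cap T_I$ which is the identity on $J\cap T_I$.
\end{theorem}

For a $p$-group $Q$ acting linearly on $X$, the \emph{Brauer quotient} is
\[
X(Q)=X^Q\Big/\sum\nolimits_{Q'\lneq Q}\Tr_{Q'}^Q(X^{Q'}).
\]
This is functorial in $X$. If $Q$ permutes a basis of $X$, then the fixed basis elements form a basis of $X(Q)$. In particular, for $Q\leq S_k$ a basis of $V$ identifies $T(Q)$ with the algebra of forms having one slot for each orbit of $Q$. Since $x^p=x$ in $\F$, the map $T^Q\to T(Q)$ is given by equating the variables in each orbit.

\begin{proof}[Proof of Theorem \ref{thm:sym}]
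(i) Choose $J$ with $O(r)$ generators such that $\alpha-g\alpha\in J\otimes H$ for all $g$. Let $\sigma=\alpha-\Pi\alpha$. Then $\sigma-g\sigma=(1-\Pi)(\alpha-g\alpha)=0$, and $\rk\Pi\alpha=O(r)$.

(ii) Let $Q$ be generated by the cycle $(1\,\cdots\,p)$. By Theorem \ref{thm:CY}, the image of $\alpha$ in $T(Q)\otimes H$ is a sum of $O(r)$ products $n\,t_n$. Lift all the factors to $Q$-invariant ones. We get $J$ with $O(r)$ generators and a $Q$-invariant $\tau\in J\otimes H$ such that $\alpha-\tau$ vanishes in the Brauer quotient. The same is then true of the symmetric map $\sigma=(1-\Pi)\alpha=(1-\Pi)(\alpha-\tau)$.
\end{proof}

To prove Theorem \ref{thm:split}, we first show that all syzygies of an ideal can be killed at linear cost, ignoring the group. We then apply this to every Brauer quotient.

\subsection{Killing cycles at linear cost}

In this subsection $I$ and the spaces $V_i$ are arbitrary. A \emph{cell algebra} $B$ is obtained by adjoining to $T$ finitely many variables, called \emph{cells}, each with a positive degree and a non-empty support in $I$. The only relations are graded commutativity and the vanishing of products with intersecting supports. Thus $B_0=T$. The algebra carries a $T$-linear derivation $d$ of degree $-1$ which preserves supports and satisfies $d^2=0$. We write $|B|$ for the number of cells, and $J(B)=dB_1$.

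Morphisms are $T$-algebra maps that preserve degrees and supports and commute with $d$. They can be defined cell by cell, in order of degree, provided that the image of each $de$ is a boundary. An \emph{extension} of $B$ is obtained by adding cells. We say that an extension or morphism \emph{kills} $B$ if it makes every cycle of positive degree a boundary.

The Koszul algebra $\mathrm K(N)$ has one cell $e_n$ of degree $1$ for each $n\in N$, with $de_n=n$. Every family $E$ also has a \emph{resolution} $\mathrm U(E)$, a cell algebra whose only homology is $T/(E)$ in degree $0$. To build it, treat the supports $S$ by increasing size, and add one cell for each element of a basis of the unwanted homology with support $S$. The boundary of each cell then involves only cells with strictly smaller support.

\begin{lemma}\label{lem:cyl}
Every morphism $f:B\to B'$ extends to a quasi-isomorphism $\tilde f:C\to B'$, where $C$ is an extension of $B$. The new cells are those of $B'$, and one cell of degree $\deg e+1$ for each cell $e$ of $B$.
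\end{lemma}

\begin{proof}
Start with $C=B'$ and $\tilde f$ the identity, and add the cells $e$ of $B$ in order of degree. At each stage $\ker\tilde f$ is acyclic, so $de-df(e)=dy$ for some $y\in\ker\tilde f$. Add $e$ and a cell $\bar e$ with $d\bar e=e-f(e)-y$. Put $\tilde f(e)=f(e)$ and $\tilde f(\bar e)=0$. As $e$ and $\bar e$ have the same support, the new algebra is $C\oplus C\,d\bar e\oplus C\bar e$. The last two summands form an acyclic complex.
\end{proof}

\begin{proposition}\label{prop:kill}
A cell algebra $B$ with $r$ cells, of degree $O(1)$, is killed by an extension with $O(r)$ cells, of degree $O(1)$.
\end{proposition}

\begin{proof}
We use induction on $|I|$, and first record a consequence of the inductive hypothesis. Given a family $E$, start from $\mathrm K(E)$ and kill the cycles with each proper support in turn, by increasing size. This allows us to map the cells of $\mathrm U(E)$ with proper support into an algebra $B_E^-$ having at most $C_0|E|$ cells, of degree at most $D_0$. Here $C_0,D_0=O(1)$. Any extension $B_E$ that kills $B_E^-$ then receives a morphism from all of $\mathrm U(E)$.

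Fix $D\geq D_0$. We show by induction on $r$ that an algebra with at most $r$ cells of degree at most $D$ is killed by an extension with at most $C_*r$ cells of degree at most $D+1$. The case $r=0$ is trivial.

By Corollary \ref{cor:smooth}, we have $J(B)\subset(N\cup E_0)$, where $|N|\leq K(\eps)r$ and $|E_0|\leq\eps r$. All these forms vanish at a point $z$ at which $N$ has independent differentials. Let $\mc O$ be the completed local ring at $z$, and define $\rho$ as in Subsection \ref{subsec:shrink}, setting the coordinates $N$ to zero. Then $N$ is a regular sequence on $\mc O'=\mc O/(\rho E_0)$, with quotient $\mc O/(N\cup E_0)$. Let $E$ consist of the components in $T$ of the Taylor expansions of the elements of $\rho E_0$. These expansions have no constant term, and $|E|\leq2^{|I|}\eps r$. Fix $\eps$ so that $C_0|E|\leq r/2$. By induction we can take $|B_E|\leq C_*r/2$.

Let $\tilde B$ be the free graded-commutative $\F[V_I]$-algebra on the cells of $B$, in which odd elements square to zero, with the same formulas for $d$. Its multilinear part is $B$. The Koszul complex of $N$ over $\mc O'$ is acyclic in positive degrees, and its boundaries contain $J(B)$. So $\tilde B$ maps to it. Composing with Taylor expansion, and sending $e_n$ to the sum of the cells for the contractions of $n$, we get a map of differential graded algebras
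\[
f_0:\tilde B\to\mathrm K(N^z)\otimes_TT/(E).
\]
It sends all cycles of positive degree to boundaries. However, it does not preserve supports, and on $\F[V_I]$ it is $g\mapsto g(z+v)$.

To correct this, let $B^\sharp$ have a cell $e_S$ of degree $\deg e$ and support $S$, for each cell $e$ of $B$ and each non-empty $S\subset I$. Let $j:\tilde B\to B^\sharp$ be the algebra map given by $g\mapsto g(z+v)$ and $e\mapsto\sum_Se_S$. Define $de_S$ to be the component of $j(de)$ with support $S$. As $J(B)$ vanishes at $z$, the element $j(de)$ has no constant term. So $j$ commutes with $d$, and $d^2=0$ on $B^\sharp$. Sending $e_S$ to $f_0(e)_S$ gives a support-preserving map on $B^\sharp$ whose composite with $j$ is $f_0$.

Lift this map along the surjective quasi-isomorphism $\mathrm K(N^z)\otimes_T\mathrm U(E)\to\mathrm K(N^z)\otimes_TT/(E)$, and compose with $\mathrm U(E)\to B_E$. (In these tensor products, terms with intersecting supports are again zero.) We get a morphism $B^\sharp\to\mathrm K(N^z)\otimes_TB_E$. It sends $j(y)$ to a boundary for every cycle $y\in B$ of positive degree. By Lemma \ref{lem:cyl}, all these $j(y)$ are boundaries in an extension $C$ of $B^\sharp$ with $O(r)+C_*r/2$ cells.

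Finally, set to zero in $C$ the cells $e_S$ with $S\not\subset\supp e$. This is compatible with $d$, since $j(de)$ then has no component with such a support. The quotient is an extension of $B$, via $e\mapsto e_{\supp e}$. If a cycle $y$ has support $S$, then the component of $j(y)$ with support $S$ becomes $y$ itself, so $y$ is a boundary. Taking $C_*$ large completes the induction.
\end{proof}

\subsection{From Brauer quotients to homotopies}

Let $\Sigma$ be a $p$-group. A \emph{permutation module} is a vector space with a basis permuted by $\Sigma$. All maps and homotopies below are equivariant.

\begin{lemma}\label{lem:ghost}
For every $\Sigma$ and $D$ there is $M$ with the following property. Let $X^0\to X^1\to\cdots\to X^M$ be chain maps between complexes of permutation modules in degrees $0,\ldots,D$. Suppose that each of them induces maps of rank at most $r$ on the homology of all Brauer quotients in positive degrees. Then the composite is homotopic to a chain map of rank $O_{\Sigma,D}(r)$ in every positive degree.
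\end{lemma}

\begin{proof}
Let $\mc I_j$ be the class of maps factoring through a direct sum of modules $\F[\Sigma/Q]$ with $|Q|\leq p^j$, and let $\mc I_{-1}=0$. Let $\mc I_j^+$ consist of the sums of such a map and a map of rank $O(r)$. These classes are stable under composition with arbitrary maps.

Suppose that $|Q|=p^j$. Maps in $\mc I_{j-1}$ vanish on Brauer quotients at $Q$. Maps from a permutation module $X$ to $\F[\Sigma/Q]$ correspond to $Q$-invariant functionals on $X$, and every functional on $X(Q)$ is induced by one of these. If an invariant functional induces zero, then it is supported on basis elements not fixed by $Q$. It is therefore a sum of traces from proper subgroups, and the corresponding map is in $\mc I_{j-1}$.

Consider the statement $(j,i)$: every composite of sufficiently many maps as in the lemma is homotopic to a chain map lying in $\mc I_j^+$ in all positive degrees, and in $\mc I_{j-1}^+$ in degrees greater than $i$. It is trivial when $p^j=|\Sigma|$ and $i=D$. Also $(j,0)$ implies $(j-1,D)$, and $(0,0)$ is the lemma. So it suffices to deduce $(j,i-1)$ from $(j,i)$ for $i\geq1$.

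Consider $f'fg$, where $g:X\to X'$ is one of the given maps and $f,f'$ are as in $(j,i)$. Modulo $\mc I_{j-1}^+$, write $f'_i=\sum_{|Q|=p^j}b_Qa_Q$, where $a_Q$ maps to a direct sum of copies of $\F[\Sigma/Q]$. At $Q$, the map $g_i$ sends cycles to boundaries, up to a space of dimension $r$. Moreover $f_id=df_{i+1}$ has rank $O(r)$ at $Q$. So $f_ig_i$ sends the cycles of $X_i(Q)$ into a space of dimension $O(r)$.

After a change of basis among the copies of $\F[\Sigma/Q]$, all but $O(r)$ of the functionals $\xi$ defining $a_Q$ annihilate this space. For each of these there is a $Q$-invariant functional $\xi'$ on $X_{i-1}$ such that $\xi f_ig_i=\xi'd$ on $X_i(Q)$. Let $a'_Q$ be the map defined by the $\xi'$, with zero in the remaining coordinates. Put $h=\sum_Qb_Qa_Q'\in\mc I_j$. Then $f'_if_ig_i-hd\in\mc I_{j-1}^+$. The homotopy $h$ changes only one other component, that in degree $i-1$, and it changes it by $dh\in\mc I_j$. This proves $(j,i-1)$.
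\end{proof}

\subsection{Proof of Theorem \ref{thm:split}}

Let $\Sigma$ be a Sylow $p$-subgroup of $S_k$. A \emph{$\Sigma$-algebra} is a cell algebra in which $\Sigma$ permutes the cells, compatibly with degrees, supports and $d$. The \emph{weight} of an element is the size of its support in $I$.

The monomials in cells and coordinate forms give a basis of a $\Sigma$-algebra $B$, permuted up to sign. A $p$-group has no non-trivial character with values in $\F^\times$, so the signs can be chosen to make $B$ a permutation module. For $Q\leq\Sigma$, a fixed monomial is uniquely a product of $Q$-orbits of cells and of coordinate forms. Consequently $B(Q)$ is a cell algebra over $T(Q)$. Its cells are the $Q$-orbits of cells whose members have pairwise disjoint supports, so $|B(Q)|\leq|B|$.

\begin{proposition}\label{prop:equiv}
Let $0\leq b\leq k$, and let $J$ be a $\Sigma$-invariant ideal generated by $r$ forms. There is a $\Sigma$-algebra $B$ with $O(r)$ cells, of weight at most $b$ and degree at most $D_b=O(1)$, with the following property. Let $U$ be any $\Sigma$-algebra with cells of weight at most $b$ and $J(U)\subset J$. Then there are an equivariant morphism $f:U\to B$ and an equivariant support-preserving linear map $h$ of degree $1$, defined in weights at most $b$, such that in these weights
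\[
f=dh+hd\ \text{ in positive degrees},\qquad dh=\mathrm{id}\ \text{ on }J.
\]
\end{proposition}

\noindent Theorem \ref{thm:split} follows. Indeed, enlarge $J$ to be $S_k$-invariant, and take $b=k$ and $U=T$. The map $dh$ is $\Sigma$-equivariant, takes values in $J(B)$, and is the identity on $J$. Since $[S_k:\Sigma]$ is prime to $p$, we can let $\Pi$ be the average of its conjugates over $S_k/\Sigma$.

\begin{proof}[Proof of Proposition \ref{prop:equiv}]
For $b=0$ take $B=T$ and $D_0=1$. Suppose that the result holds for $b-1$. Call a $\Sigma$-algebra \emph{admissible} if it has $O(r)$ cells, of weight less than $b$ and degree at most $D_{b-1}$.

\smallskip\noindent\textbf{Step 1.} We claim that every admissible $B'$ has a morphism to an admissible $B''$ which has rank $O(r)$ on the homology of all Brauer quotients, in weight $b$ and positive degrees. By composing morphisms, it suffices to treat one subgroup $Q$.

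Let $C$ be the extension of $B'(Q)$ given by Proposition \ref{prop:kill}, and let $C^-$ be its subalgebra on the cells of weight less than $b$. In weight $b$ the complex $C^-$ has codimension $O(r)$ in $C$. So the homology of $B'(Q)$ in this weight and positive degrees has an image of dimension $O(r)$ in that of $C^-$. It is thus enough to find $B'\to B''$ such that $B'(Q)\to B''(Q)$ extends to $C^-$.

For each new cell $e$ of $C^-$ of degree $1$, lift $de$ to a $Q$-invariant form $n$. Add to $B'$ cells indexed by the cosets $gQ$, with boundaries $gn$. This provides images for the cells of degree $1$. Now apply the inductive hypothesis with $U$ the current algebra and with its own ideal $J(U)$. The identity $f=dh+hd$ passes to Brauer quotients, so $f$ kills their cycles of positive degree in weights less than $b$. We can therefore map the cells of degree $2$. Repeating this $O(1)$ times proves the claim.

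\smallskip\noindent\textbf{Step 2.} Let $B^0$ be the algebra given for $J$ and $b-1$. Construct $B^0\to\cdots\to B^M$ by Step 1, and let $X^n$ be the part of $B^n$ of weight $b$. These complexes lie in degrees at most $kD_{b-1}$, whatever $M$ is. So Lemma \ref{lem:ghost} applies to the composite $F:X^0\to X^M$ for some $M=O(1)$. It gives a homotopy $h_0$ such that $g=F-dh_0-h_0d$ has rank $O(r)$ in positive degrees. Keeping only the support-preserving part of $h_0$ changes this bound by a constant factor, so we assume that $h_0$ and $g$ preserve supports.

Let $J_b$ be the part of $J$ of weight $b$. The generators of $J$ of smaller weight lie in $J(B^0)$, by the inductive hypothesis with $U=T$. So $J_b$ lies in $dX^0_1$ up to a space of dimension $r$. Since $g_0d=dg_1$, the space $g_0(J_b)$ has dimension $O(r)$.

In each $X^M_i$, any subspace of dimension $O(r)$ lies in a direct summand of dimension $O(r)$ which is a permutation module graded by supports. To see this, group the orbits of monomials by their type, writing $X_i^M=\bigoplus_tM_t\otimes W_t$ with $O(1)$ modules $M_t$ of bounded dimension. The subspace then lies in $\bigoplus_tM_t\otimes W'_t$, for subspaces $W'_t\leq W_t$ of dimension $O(r)$.

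Working down from the top degree, we get a subcomplex $Y\subset X^M$ of such summands, containing $g_0(J_b)$ and the images of the $g_i$ with $i\geq1$. Let $\pi:X^M_0\to Y_0$ be an equivariant support-preserving projection. Let $g':X^0\to Y$ equal $g$ in positive degrees and $\pi g_0$ in degree $0$; this is a chain map.

Define $B$ by adding to $B^M$ a cell $\hat y$ of degree $\deg y+1$ for each $y$ in the permutation basis of $Y$, with $d\hat y=y-\widehat{dy}$. We can take $D_b=kD_{b-1}+1$. Put $h_1(x)=h_0(x)+\widehat{g'(x)}$. Then
\[
dh_1+h_1d=F-g+g'.
\]
The right side equals $F$ in positive degrees, and is the identity on $J_b$.

\smallskip\noindent\textbf{Step 3.} Given $U$, let $U^-$ be its subalgebra on the cells of weight less than $b$, and let $f^-:U^-\to B^0$ be given by the inductive hypothesis. Composing with $B^0\to B$ defines $f$ on $U^-$, and defines $h$ in weights less than $b$. In weight $b$, let $h=h_1f^-$ on $U^-$. For each cell $e$ of weight $b$, put $h(e)=0$ and $f(e)=h(de)$.

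Both required identities now hold in weight $b$. It remains to check that $f$ commutes with $d$ on these cells. We have $df(e)=dh(de)$. If $\deg e\geq2$, this equals $(dh+hd)(de)=f(de)$. If $\deg e=1$, it equals $de$, because $de\in J_b$. Hence $f$ is a morphism.
\end{proof}

\begin{remark}\label{rem:scalar}
The ideal $J'$ in Theorem \ref{thm:split} may have generators with support $I$, and the example in \cite{Mil1} shows that they cannot always be avoided. For a map with values in $H$ each of them contributes only $1$ to the rank, whereas for a scalar form they are not controlled by partition rank. This is why our argument gives Theorems \ref{thm:main} and \ref{thm:nil} in all characteristics, but does not settle the polynomial inverse conjecture for complex-valued functions when $p\leq k$.
\end{remark}

\end{document}
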